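\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
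\DeclareMathOperator{\sgn}{sgn}

\title[Periodic points of prevalent smooth diffeomorphisms]
{At Most Exponential Growth of Periodic Points for Prevalent
\(C^\infty\) Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37C20, 37C25, 37C35, 32U05, 60G15}
\keywords{periodic points, Arnold's problem, prevalence, interpolation,
plurisubharmonic functions, Gaussian fields}

\begin{document}

\begin{abstract}
We study Arnold's problem on the growth of the number of periodic points,
with ``almost every'' understood, as by Kaloshin and Hunt, in the sense of
prevalence.  We prove that a prevalent \(C^\infty\) diffeomorphism of a
closed manifold of any dimension has at most \(e^{Cn}\) points of period
\(n\), and that the multipliers of all these points lie at distance at
least \(e^{-Cn}\) from the unit circle.  The previous bound was
\(\exp(Cn^{1+\delta})\).  One infinitely smooth Gaussian perturbation works
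for every base map.  The main ingredient is a deterministic interpolation
theorem: a periodic orbit of length \(n\) that is not close to a multiple
cover has a point which a very smooth function separates from all the
others at cost \(e^{O(n)}\).  It follows from a dichotomy.  Nearly collinear
parts of an orbit cannot be very recurrent, and repeated failure of
collinearity makes holomorphic interpolation cheap.  A first-moment bound
for nearly closed orbits, marked by their multipliers, completes the proof.
\end{abstract}

\maketitle

\section{Introduction}

The number \(P_n(f)\) of fixed points of the \(n\)-th iterate of a
diffeomorphism \(f\) is one of its simplest invariants.  Artin and Mazur
\cite{AM} showed that the number of isolated fixed points of \(f^n\) grows
at most exponentially for a dense set of maps; see also \cite{K99}.  This
behavior is not topologically generic.  Kaloshin \cite{K00} found open sets
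of \(C^r\) diffeomorphisms, \(2\leq r<\infty\), in which a generic map has
arbitrarily fast growth, and the same happens for \(r=\infty\) in every
dimension at least two; see \cite{Berger} and the references there.  Arnold
\cite[Problem~1992-13]{Arnold} asked for a proof that the growth is
nevertheless at most exponential for almost every smooth map.

The answer depends on the meaning of ``almost every''.  For almost every
parameter in a Baire-generic finite-parameter family, which is Arnold's own
formulation, Berger \cite{Berger} gave a negative answer in finite
smoothness; see \cite{Typical} for recent work on \(C^\infty\) maps.
Kaloshin and Hunt \cite{KH01,KH07} took up the problem in the
measure-theoretic sense of \emph{prevalence} \cite{HSY}.  They proved that a
prevalent \(C^r\) diffeomorphism, \(1<r\leq\infty\), satisfies
\[
 P_n(f)\leq\exp(C_\delta n^{1+\delta})\qquad\text{for every }\delta>0.
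\]
To our knowledge this has remained the best published bound.

We prove the exponential bound for prevalent \(C^\infty\) diffeomorphisms,
in every dimension.  Let \(M\subset\R^m\) have dimension \(d\geq1\) and be of
one of two types.  Either \(M\) is a closed smooth submanifold, \(U\) is a
small tubular neighborhood, and \(\pi\colon U\to M\) is the nearest-point
projection; or \(M\) is a closed ball, \(U\) is its interior, and \(\pi\) is
the identity.  The second case is the setting of \cite{KH07}.  For
\(2\leq r\leq\infty\), put
\[
 \cD^r=\{G\in C^r(M,\R^m):G(M)\subset U,\ \pi\circ G\colon M\to M
 \text{ is an embedding}\}.
\]
This set is open.  If \(M\) has no boundary, the maps \(\pi\circ G\) are
exactly the \(C^r\) diffeomorphisms of \(M\).

Let \(W\colon\R^m\to\R^m\) be the centered stationary Gaussian field whose
components are independent and have spectral density
\begin{equation}\label{eq:density}
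 \exp\bigl(-\log^2(2+|\xi|)\bigr),\qquad\xi\in\R^m.
\end{equation}
All moments of this density are finite, so \(W\) is almost surely
\(C^\infty\).

\begin{theorem}[Main theorem]\label{thm:main}
Fix \(F\in C^2(M,\R^m)\).  Almost surely, if \(F+W\in\cD^2\), then for
\(f=\pi\circ(F+W)\) there is \(C<\infty\) with the following properties.
For every \(n\geq1\), every fixed point \(x\) of \(f^n\), and every
eigenvalue \(\lambda\) of \(Df^n(x)\),
\begin{equation}\label{eq:hyp}
 \bigl||\lambda|-1\bigr|\geq e^{-Cn}.
\end{equation}
Moreover, for every \(n\geq1\),
\begin{equation}\label{eq:count}
 P_n(f)\leq e^{Cn}.
\end{equation}
\end{theorem}

Recall from \cite{HSY} that a Borel subset of a complete metric linear space
is \emph{shy} if one compactly supported Borel probability measure, the
\emph{probe}, gives measure zero to all its translates.  A property is
prevalent if it fails only on a shy set.

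\begin{corollary}\label{cor:prevalent}
For a prevalent \(G\in\cD^\infty\), the map \(f=\pi\circ G\) satisfies
\eqref{eq:hyp} and \eqref{eq:count} for some \(C\).  The same holds in
\(\cD^r\) for \(2\leq r<\infty\).
\end{corollary}

The form of \eqref{eq:count} cannot be improved, because \(P_n\) grows
exponentially on the open set of maps with a horseshoe.

Infinite smoothness is the main difficulty.  The probe is fixed before the
map, so it cannot be adapted to the growth of the derivatives of \(F\).  To
make an orbit of period \(n\) hyperbolic, one changes the \(1\)-jet of the
map at one point of the orbit and leaves it unchanged at the others.  The
points may be exponentially close, and a bump of width \(e^{-cn}\) has
superexponential cost for a \(C^\infty\) probe.  A loss of this kind appears
in the work of Canzani and Galkowski on closed geodesics \cite{CG}, where
the exponent deteriorates as the smoothness grows.  Kaloshin and Hunt use
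Newton interpolation polynomials instead of bumps.  The cost is then
governed by the product of the distances from the chosen point to the other
points, and each of an unbounded number of scales can contribute a factor
\(e^{cn}\).

We keep their strategy of perturbing a single jet, and their distinction
between simple orbits and near-multiple covers.  The new step is
Theorem~\ref{thm:interp}, which separates one point of a simple orbit from
the rest at cost \(e^{O(n)}\).  If a cluster of orbit points is nearly
collinear over a range of scales, then each close return forces a valley in
the graph of a Lipschitz function.  The whole range then costs only one
factor \(e^{O(n)}\).  The range ends at a non-collinear triple, and
repeating the construction gives a ternary tree of clusters.  Three
non-collinear points are cut out by conics, so the \(3^t\) points of a
generation behave like the zero set of functions of degree less than
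\((11/4)^t\).  A determinant inequality turns this saving into geometric
decay of the cost of earlier scales.

The probabilistic input is a first-moment bound in the spirit of the
Kac--Rice formula \cite{AW}, in which a nearly closed orbit is marked by
the position of its multipliers.  Near-multiple covers are handled by a
quantitative version of the virtual periods of Chow, Mallet-Paret, and
Yorke \cite{CMY}.

Section~\ref{sec:cycles} introduces cycles and clusters.
Section~\ref{sec:flat} treats collinear clusters, and
Section~\ref{sec:interp} proves the interpolation theorem.
Section~\ref{sec:moment} contains the first-moment bound.  In
Section~\ref{sec:covers} we exclude multiple covers and prove
Theorem~\ref{thm:main}.  The last section describes the limits of the
result, and an appendix records a Gaussian regression formula.

\section{Cycles, depth, and clusters}\label{sec:cycles}

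Fix an integer \(\Lambda\geq4\) and write \(\lg=\log_\Lambda\).  Constants
\(c,C\) depend only on \(\Lambda\) and on \((M,U,\pi)\).  The integer \(N\)
is always large in terms of the same data.

\begin{definition}\label{def:cycle}
A \emph{cycle} of period \(k\) is a \(k\)-periodic sequence
\((x_i)_{i\in\Z}\) in \(\R^m\), with \(x_0,\dots,x_{k-1}\) distinct,
together with a \(k\)-periodic sequence of matrices \(A_i\) of norm at most
\(\Lambda\), such that for all \(i,j\),
\begin{gather}
 \Lambda^{-1}|x_j-x_i|\leq|x_{j+1}-x_{i+1}|\leq\Lambda|x_j-x_i|,
 \label{eq:C1}\\
 \begin{gathered}
 \|A_j-A_i\|\leq\Lambda|x_j-x_i|,\\
 |x_{j+1}-x_{i+1}-A_i(x_j-x_i)|\leq\Lambda|x_j-x_i|^2.
 \end{gathered}
 \label{eq:C2}
\end{gather}
Put \(v(i,j)=-\lg|x_j-x_i|\).  The cycle is \emph{\(N\)-simple} if
\(k\leq N\) and
\[
 \min_i v(i,i+p)\leq\max\{\sqrt N,Np/k\}+1\qquad(0<p<k).
\]
\end{definition}

Until the end of Section~\ref{sec:interp}, an \(N\)-simple cycle is fixed.
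Define the \emph{depth} \(u(i,j)\) as the maximum of
\(\min_s v(i_s,i_{s+1})\) over all chains \(i=i_0,\dots,i_q=j\).  Chains
with fewer than \(k\) links suffice, so
\begin{equation}\label{eq:uv}
 \Lambda^{-u(i,j)}\leq|x_j-x_i|\leq k\Lambda^{-u(i,j)}.
\end{equation}
The depth satisfies the ultrametric inequality
\(u(i,j)\geq\min\{u(i,l),u(l,j)\}\).  By \eqref{eq:C1}, the function
\(t\mapsto u(i+t,j+t)\) is \(1\)-Lipschitz when \(x_i\neq x_j\).  Simplicity
gives
\begin{equation}\label{eq:simple}
 \min_i u(i,i+p)\leq2\max\{\sqrt N,Np/k\}\qquad(0<p<k),
\end{equation}
and it also shows that all finite depths are less than \(3N\).

A \emph{cluster of depth \(L\)} is a set \(Q(i,L)=\{j:u(i,j)\geq L\}\).  We
view it as a \(k\)-periodic subset of \(\Z\), or as the corresponding finite
set of points.  Cardinalities and sums refer to the latter.  A cluster
\(Q\) of depth \(L\) is \emph{admissible} if
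\[
 L\geq\sqrt N,\qquad(|Q|-1)L\leq5N.
\]
The next lemma is a standard marker argument; compare \cite{Krieger}.

\begin{lemma}\label{lem:marker}
Every cluster \(Q\) of depth \(L\geq\sqrt N\) contains an admissible
cluster of depth \(5L\).
\end{lemma}

\begin{proof}
If \(L\geq N\), clusters of depth \(5L\) are single points.  Otherwise put
\(T=\lfloor Lk/N\rfloor<k\) and \(\omega_i=Q(i,3L)\).  By
\eqref{eq:simple}, the sequence \(\omega\) has no period in \([1,T]\).  Call
\((\omega_{i+t})_{|t|\leq2T}\) the window at \(i\).

We claim that the window at some point of \(Q\) has no period in \([1,T]\).
Take \(i\in Q\) and suppose that its window has a period \(p\leq T\).  Let
\(e\geq i+2T\) be maximal such that \(\omega\) is \(p\)-periodic on
\([i-2T,e]\), and choose \(i'\in(e-p,e]\) congruent to \(i\) modulo \(p\).
Then \(\omega_{i'}=\omega_i\), so \(i'\in Q\).  If the window at \(i'\) had
a period \(q\leq T\), we would have
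\[
 \omega_{e+1}=\omega_{e+1-q}=\omega_{e+1-q-p}=\omega_{e+1-p},
\]
contrary to the choice of \(e\).  This proves the claim.

Let \(i\in Q\) have such a window.  Since \(T\leq L\), all elements of
\(Q(i,5L)\) have the same window, so distinct elements differ by more than
\(T\).  Hence \(|Q(i,5L)|\leq N/L\).
\end{proof}

There are at most \(N^2\) secants, so a random unit vector \(\bn\) satisfies
\begin{equation}\label{eq:generic}
 |\langle\bn,x_j-x_i\rangle|\geq N^{-3}|x_j-x_i|\qquad\text{for all }i,j
\end{equation}
with positive probability.  Fix such a vector and define the signed length
\[
 \ell_{i,j}=\sgn\langle\bn,x_j-x_i\rangle\,|x_j-x_i|.
\]

\begin{lemma}[Distortion]\label{lem:distortion}
Suppose that \(x_i\neq x_j\) and \(x_{i'}\neq x_{j'}\), that the four points
have mutual distances at most \(\rho\), and that the lines \(x_ix_j\) and
\(x_{i'}x_{j'}\) make an angle at most \(\theta\).  If \(t\geq0\) and
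\(\Lambda^{3t}(\rho+\theta)\leq N^{-4}\), then
\[
 \frac{\ell_{i+t,j+t}}{\ell_{i,j}}
 =\bigl(1+O(N^{-4})\bigr)\frac{\ell_{i'+t,j'+t}}{\ell_{i',j'}}.
\]
\end{lemma}

\begin{proof}
Put \(e_s=(x_{j+s}-x_{i+s})/|x_j-x_i|\), and define \(e'_s\) likewise.
After exchanging \(i'\) and \(j'\) if necessary, \(|e_0-e_0'|\leq\theta\).
By \eqref{eq:C1} and \eqref{eq:C2},
\[
 |e_{s+1}-e'_{s+1}|\leq\Lambda|e_s-e_s'|+3\Lambda^{2s+1}\rho.
\]
Induction gives \(|e_s-e_s'|\leq\Lambda^{2s}(\rho+\theta)\).  Since
\(|e_s|\geq\Lambda^{-s}\), we get \(|e_s-e'_s|\leq N^{-4}|e_s|\) for
\(s\leq t\).  The signs agree by \eqref{eq:generic}.
\end{proof}

\section{A deterministic bound for collinear clusters}\label{sec:flat}

Let \(Q\) be an admissible cluster of depth \(L\).  A triple \((i;j,j')\) of
distinct points of \(Q\) is \emph{bent} if
\[
 4L\leq u(i,j)\leq u(i,j')
\]
and the lines \(x_ix_j\) and \(x_ix_{j'}\) make an angle at least
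\(\Lambda^{-u(i,j)/8}\).  Let \(X=X(Q)\) be the least value of \(u(i,j')\)
over all bent triples, and put \(X=3N\) if there is none.  We show that all
scales down to depth \(X\) together cost \(O(N)\), however large \(X/L\) is.

For a real function \(\Phi\), call \([a,b]\) a \emph{\(y\)-valley} if
\(\min_{[a,b]}\Phi\leq\min\{\Phi(a),\Phi(b)\}-y\).

\begin{lemma}\label{lem:valley}
Let \(\Phi\) be piecewise linear and \(1\)-Lipschitz on a compact interval
of length at most \(k\).  Let \(V(y)\) be the largest number of
\(y\)-valleys with disjoint interiors.  Then
\(\int_0^\infty V(y)\dd y\leq k\).
\end{lemma}

\begin{proof}
For a vertex \(t\), let \(J_t\) be the set of \(y>0\) such that the
component of \(\{\Phi<\Phi(t)+y\}\) containing \(t\) avoids the endpoints of
the domain and has \(t\) as its leftmost minimum point.  The leftmost
minimum point \(t\) of a \(y\)-valley is a vertex with \(y\in J_t\).  Hence
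\(\int V\leq\sum_t|J_t|\).  For each level \(h\), the vertices with
\(h-\Phi(t)\in J_t\) lie in distinct components of \(\{\Phi<h\}\), whose
left endpoints belong to \(\Phi^{-1}(h)\).  Therefore
\(\sum_t|J_t|\leq\int\#\Phi^{-1}(h)\dd h\), which is the total variation of
\(\Phi\).
\end{proof}

\begin{proposition}[Cost of a collinear range]\label{prop:flat}
For every admissible cluster \(Q\) and every \(i\in Q\),
\[
 \sum_{j\in Q\setminus\{i\}}\min\{u(i,j),X(Q)\}\leq CN.
\]
\end{proposition}

\begin{proof}
For \(s\in Q\subset\Z\), let \(s^+\) be the next element of \(Q\), and call
\(s^+-s\) a gap.  Choose \(b(s)\in Q\) maximizing \(u(s,b)\) subject to
\(u(s,b)<X\), and put
\[
 \mu_s=\frac{\ell_{s+t,\,b(s)+t}}{\ell_{s,\,b(s)}},\qquad t=s^+-s.
\]
If there is no such \(b\), put \(\mu_s=1\).  Let \(\Pi\) be a nonvanishing
function on \(Q\) with \(\Pi(s^+)=\mu_s\Pi(s)\), and let
\(\Phi=-\lg|\Pi|\), interpolated linearly.  By \eqref{eq:C1}, \(\Phi\) is
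\(1\)-Lipschitz.

Fix \(y\) with \(8L\leq y\leq X/100\).  Call a pair \((a,b)\) in \(Q\) a
\emph{\(y\)-secant} if \(y/2\leq u(a,b)<X\).  By the definition of \(X\),
two \(y\)-secants with a common endpoint make an angle less than
\(\Lambda^{-y/16}\).  If \((a,b)\) and \((a',b')\) are \(y\)-secants in the
same cluster of depth \(y/2\), then one of \((a,a')\) and \((a,b')\) is a
\(y\)-secant, by the ultrametric inequality.  So \((a,b)\) and \((a',b')\)
make an angle at most \(2\Lambda^{-y/16}\).  Since \(y\geq\sqrt N\),
Lemma~\ref{lem:distortion} applies to them for all \(t\leq y/100\).

\smallskip
\noindent\emph{Claim.}  Let \(0\leq j<j'<k\) belong to \(Q\), and put
\(p=j'-j\) and \(\lambda=\Pi(j')/\Pi(j)\).  Suppose that
\[
 u(j,j')\geq y,\qquad\lambda>0,\qquad p\leq\frac{kX}{100N},
\]
and that all gaps in \([j,j']\) are at most \(y/100\).  Then \([j,j']\) is a
\(y/3\)-valley of \(\Phi\).
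\smallskip

Put \(g(t)=u(t,t+p)\).  Let \(I\) be the maximal interval of integers
containing \(j\) on which \(g\geq y/2\).  For \(t\in\Z\), let
\(\bar t\in[j,j')\) be congruent to \(t\) modulo \(p\).  If \(t\in I\), the
chain from \(t\) to \(\bar t\) in steps of \(p\) shows that
\(u(t,\bar t)\geq y/2\).  Hence the \(p\)-periodic set
\(\bar Q=\{t:\bar t\in Q\}\), whose gaps are at most \(y/100\), coincides
with \(Q\) on \(I\).  Extend \(\Pi\) from \(Q\cap[j,j']\) to a function
\(\bar\Pi\) on \(\bar Q\) by \(\bar\Pi(s+p)=\lambda\bar\Pi(s)\).  Then
\(\bar\Phi=-\lg|\bar\Pi|\) is \(1\)-Lipschitz and
\begin{equation}\label{eq:drift}
 \bar\Phi(s+p)=\bar\Phi(s)-\lg\lambda.
\end{equation}

Let \(s\in\bar Q\cap I\) and \(g(s)<X\).  Then \((s,s+p)\) is a \(y\)-secant
in \(Q(\bar s,y/2)\).  One of its endpoints has depth less than \(X\) from
\(\bar s\).  So \(b(\bar s)\) exists, and \((\bar s,b(\bar s))\) is a
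\(y\)-secant in the same cluster.  By Lemma~\ref{lem:distortion}, passing
from \(s\) to the next element of \(\bar Q\) multiplies \(\ell_{s,s+p}\) by
\((1+O(N^{-4}))\mu_{\bar s}\).  Consequently, if \(s<s'\leq s+k\) lie in
\(\bar Q\cap I\) and \(g<X\) on \([s,s']\), then
\begin{equation}\label{eq:track}
 \begin{aligned}
 \frac{\ell_{s',s'+p}}{\ell_{s,s+p}}
 &=\bigl(1+O(N^{-3})\bigr)\frac{\bar\Pi(s')}{\bar\Pi(s)},\\
 g(s')-g(s)&=\bar\Phi(s')-\bar\Phi(s)+O(\lg N).
 \end{aligned}
\end{equation}

We first show that \(g<X\) on \(I\).  The function \(g\) is \(k\)-periodic
and \(1\)-Lipschitz, and \(\min g\leq X/50\) by \eqref{eq:simple}.  Suppose
that \(g(t)\geq X\) for some \(t\in I\).  Then \(I\) contains an interval of
length less than \(k\) on which \(g\) stays below \(X\) and rises from below
\(X/4\) to at least \(X-1\).  It also contains one on which \(g\) falls in
the same way.  Apply \eqref{eq:track} to the first and last points of
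\(\bar Q\) in these intervals.  It shows that \(\bar\Phi\) rises by more
than \(X/2\) on one and falls by more than \(X/2\) on the other.  Since
\(p\leq X/100\), \eqref{eq:drift} then forces both \(\lambda<1\) and
\(\lambda>1\), which is impossible.

Next, \(I\neq\Z\).  Otherwise \eqref{eq:track} and \(\lambda>0\) would give
the same sign to all the numbers \(\ell_{j+qp,\,j+(q+1)p}\), \(q\in\Z\).
The periodic sequence \(\langle\bn,x_{j+qp}\rangle\) would then be strictly
monotone.

Thus \(I\) has length less than \(k\).  Let \(s_-\) and \(s_+\) be the first
and last points of \(\bar Q\cap I\).  We have
\(g(s_\pm)\leq y/2+y/100+1\) and \(g(j)\geq y\).  Hence \(s_-<j<s_+\), and
\eqref{eq:track} gives \(\bar\Phi(s_\pm)\leq\Phi(j)-y/3\).  If
\(\lambda\leq1\), then \eqref{eq:drift} gives
\[
 \Phi(\bar s_+)\leq\bar\Phi(s_+)\leq\Phi(j)-y/3\leq\Phi(j')-y/3.
\]
If \(\lambda>1\), then \(\bar s_-\geq s_-+p\), and
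\[
 \Phi(\bar s_-)\leq\bar\Phi(s_-)-\lg\lambda\leq\Phi(j')-y/3
 \leq\Phi(j)-y/3.
\]
This proves the claim.

Now put \(\cN(y)=|Q\cap Q(i,y)|\).  Let \(\Gamma(y)\) be the number of gaps
per period that exceed \(y\), so that \(\int_0^\infty\Gamma=k\).  Let \(V\)
count the valleys of \(\Phi\) in \([0,k]\).  Split \(Q(i,y)\cap[0,k)\) into
two classes according to the sign of \(\Pi\).  By the claim, an interval
between consecutive points of one class is longer than \(kX/(100N)\), or
contains a gap exceeding \(y/100\), or is a \(y/3\)-valley.  Hence
\[
 \cN(y)\leq2+2\left(\frac{100N}X+\Gamma(y/100)+V(y/3)\right)
 \qquad(8L\leq y\leq X/100).
\]
The sum in the proposition equals \(\int_0^X(\cN-1)\).  Since \(\cN\) is
nonincreasing, this is at most \(100\int_0^{X/100}(\cN-1)\).  The range
\(y\leq8L\) contributes \(O(N)\) by admissibility.  The rest contributes
\(O(N)\) by the last display, Lemma~\ref{lem:valley}, and \(X\leq3N\).
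\end{proof}

\section{Interpolation at exponential cost}\label{sec:interp}

We now organize the bent triples into a rooted ternary tree of admissible
clusters.  Write \(L(Q)\) for the depth of a node.  The root \(Q_0\) is an
admissible cluster of depth \(5\sqrt N\), given by Lemma~\ref{lem:marker}.
A node with no bent triple is a leaf.  In any other node \(Q\), choose a
bent triple attaining \(X=X(Q)\).  Its points are at mutual distance at
least \(\frac12\Lambda^{-9X/8}\), so their clusters of depth \(10X\) are
disjoint.  In each of these, Lemma~\ref{lem:marker} gives an admissible
cluster of depth \(50X\).  These three clusters are the children of \(Q\).

For a child \(Q'\) of \(Q\) we have
\begin{equation}\label{eq:growth}
 200L(Q)\leq L(Q')\leq150N,
\end{equation}
so the tree is finite.  Proposition~\ref{prop:flat} gives
\begin{equation}\label{eq:shell}
 \begin{aligned}
 \sum_{a\in Q\setminus Q'}u(a,x)&\leq CN
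 &&\text{if \(Q'\) is a child of \(Q\) and \(x\in Q'\)},\\
 \sum_{a\in Q\setminus\{x\}}u(a,x)&\leq CN
 &&\text{if \(Q\) is a leaf and \(x\in Q\)}.
 \end{aligned}
\end{equation}
Adding these bounds along a branch would lose a factor equal to its length.
The next four lemmas remove that loss.  We regard the points of the cycle as
points of \(\C^m\), and we set
\[
 \nu=11/4.
\]
What matters is that \(\nu<3\).  The construction is a quantitative estimate
of a multipoint Seshadri constant, in the plurisubharmonic form of Demailly
\cite{Dem92a}.

\begin{lemma}[Three poles]\label{lem:three}
Let \(Q\) be a node with chosen bent triple \((i;j,j')\), and let
\(c_0,c_1,c_2\) be points of the three corresponding children.  There is a
plurisubharmonic function \(\psi\) on \(\C^m\) such that
\[
 \psi(z)=\nu\lg|z-c_0|\qquad\text{for }|z-c_0|\geq\Lambda^{-L(Q)},
\]
and such that \(\psi(z)-\lg|z-c_r|\) is constant on
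\(0<|z-c_r|\leq\Lambda^{-43X}\) for \(r=0,1,2\).
\end{lemma}

\begin{proof}
Put \(Y=u(i,j)\), so that \(4L(Q)\leq Y\leq X\).  Translate so that
\(c_0=0\), and write \(c_1=ae_1\) and \(c_2=be_2\) with real unit vectors
\(e_1,e_2\).  The points \(c_r\) are within \(k\Lambda^{-10X}\) of the
points of the triple.  Hence
\[
 \tfrac12\Lambda^{-X}\leq a,b\leq2k\Lambda^{-Y},
\]
and the lines spanned by \(e_1\) and \(e_2\) make an angle at least
\(\frac12\Lambda^{-Y/8}\).  Write \(z=z_1e_1+z_2e_2+z'\) with
\(z'\perp e_1,e_2\), and put \(\|z\|=\max\{|z_1|,|z_2|,|z'|\}\).  Then
\(|z|/3\leq\|z\|\leq C\Lambda^{Y/8}|z|\).  Consider the plurisubharmonic
function
\[
 \psi_1=\tfrac98\lg\max\bigl\{|z_1(z_1-a)|,\ |z_2(z_2-b)|,\ |z_1z_2|,\
 a|z'|,\ |z'|^2\bigr\}.
\]

For \(|z|\geq\Lambda^{-0.9Y}\), the maximum is comparable to \(\|z\|^2\), so
\[
 -C\leq\psi_1-\tfrac94\lg|z|\leq\tfrac9{32}Y+C.
\]
Put \(\chi=\nu\lg|z|+0.43Y\).  The difference \(\chi-\frac94\lg|z|\) equals
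\(-0.02Y\) when \(|z|=\Lambda^{-0.9Y}\), and it is at least \(0.305Y\) when
\(|z|\geq\Lambda^{-Y/4}\).  So \(\chi<\psi_1\) in the first case and
\(\chi>\psi_1\) in the second.  Replace \(\psi_1\) by
\(\max\{\psi_1,\chi\}\) on \(|z|\geq\Lambda^{-0.9Y}\).

The three balls \(|z-c_r|\leq\Lambda^{-3X}\) are disjoint and lie in
\(|z|<\Lambda^{-0.9Y}\).  On the \(r\)-th ball, the maximum defining
\(\psi_1\) lies between \(c\min\{a,b\}\|z-c_r\|\) and \(\|z-c_r\|\).  Hence
\[
 \bigl|\psi_1-\tfrac98\lg|z-c_r|\bigr|\leq\tfrac94X.
\]
The function \(\chi_r=\lg|z-c_r|-3X\) is therefore smaller than \(\psi_1\)
on the boundary of this ball, and larger when
\(0<|z-c_r|\leq\Lambda^{-43X}\).  Replace \(\psi_1\) by
\(\max\{\psi_1,\chi_r\}\) on the ball.

All these replacements preserve plurisubharmonicity.  Subtracting \(0.43Y\)
from the resulting function gives \(\psi\).
\end{proof}

Write \(\mathcal G_t(Q)\) for the set of descendants of \(Q\) exactly \(t\)
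generations below it.  These are at most \(3^t\) disjoint clusters.

\begin{lemma}\label{lem:weight}
Let \(Z\) consist of one point from each member of \(\mathcal G_t(Q)\).
There are a point \(c\in Q\) and a plurisubharmonic function \(\varphi\) on
\(\C^m\) such that
\[
 \varphi(z)=\nu^t\lg|z-c|\qquad\text{for }|z-c|\geq\Lambda^{-L(Q)},
\]
and \(\varphi(z)-\lg|z-x|\) is bounded above near each \(x\in Z\).
\end{lemma}

\begin{proof}
If \(t=0\) or \(Z\) is empty, take \(\varphi=\nu^t\lg|z-c|\), with
\(c\in Z\) in the first case.  Otherwise, let \((c_r,\varphi_r)\) be given by
induction for the three children, and let \(\psi\) be given by
Lemma~\ref{lem:three}.  On the annulus
\(\Lambda^{-50X}\leq|z-c_r|\leq\Lambda^{-43X}\), the functions
\(\nu^{t-1}\psi\) and \(\varphi_r\) differ by a constant.  Inside the
annulus, replace \(\nu^{t-1}\psi\) by \(\varphi_r\) plus this constant.
\end{proof}

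Let \(\B\) be the unit ball of \(\C^m\) centered at a point of \(Q_0\).  The
diameter of \(Q_0\) tends to zero as \(N\to\infty\).  For
\(\cA\subset Q_0\) and \(x\in Q_0\setminus\cA\), define the cost
\[
 w_{\cA}(x)=-\lg\sup\bigl\{|h(x)|:
 h\text{ holomorphic on }\B,\ |h|\leq1,\ h|_{\cA}=0\bigr\}.
\]
Multiplying functions shows that \(w_{\cA\cup\cA'}\leq w_{\cA}+w_{\cA'}\).
The product of the affine functions
\(\Lambda^{-1}\langle z-a,x-a\rangle/|x-a|\), \(a\in\cA\), is bounded by one
on \(2\B\).  It shows that
\begin{equation}\label{eq:naive}
 w_{\cA}(x)\leq\sum_{a\in\cA}\bigl(u(a,x)+1\bigr).
\end{equation}

The next lemma exchanges the roles of two sets.  One function that vanishes
on \(Z\) and is not too small on \(\cA\) bounds the \emph{total} cost of
separating the points of \(Z\) from \(\cA\).

\begin{lemma}[Reciprocity]\label{lem:recip}
Let \(\cA,Z\subset Q_0\) be disjoint.  Let \(\phi\) be holomorphic on
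\(2\B\), with \(|\phi|\leq1\) and \(\phi|_Z=0\).  Put
\(\beta(x)=\sum_{y\in Z\setminus\{x\}}(u(x,y)+1)\).  Then
\[
 \sum_{x\in Z}\bigl(w_{\cA}(x)-\beta(x)-3\lg N\bigr)_+
 \leq-\sum_{a\in\cA}\lg|\phi(a)|.
\]
\end{lemma}

\begin{proof}
We work in the Bergman space of \(2\B\), with its norm scaled so that
\(\sup_{\B}|h|\leq\|h\|\leq C\sup_{2\B}|h|\).  Let \(\kappa_x\) be the
reproducing kernel at \(x\), and let \(E\) be the span of the \(\kappa_a\),
\(a\in\cA\).  The adjoint \(T\) of multiplication by \(\phi\) is a
contraction with \(T\kappa_x=\overline{\phi(x)}\kappa_x\).  It preserves
\(E\), and
\[
 |\det T|_E|=\prod_{a\in\cA}|\phi(a)|.
\]

Let \(Z'\) be the set of \(x\in Z\) whose term in the sum is positive.  We
may assume that \(Z'\) is nonempty.  For \(x\in Z'\), put
\(\epsilon_x=\Lambda^{-w_{\cA}(x)}\), and let \(\tilde\kappa_x\) be the
orthogonal projection of \(\kappa_x\) on \(E\).  The space \(E^\perp\)
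consists of the functions vanishing on \(\cA\), so
\(\|\kappa_x-\tilde\kappa_x\|\leq\epsilon_x\).  Since \(T\kappa_x=0\), we
also have \(\|T\tilde\kappa_x\|\leq\epsilon_x\).

The products used in \eqref{eq:naive} give polynomials \(p_y\), \(y\in Z'\),
with \(p_y(x)=\delta_{xy}\) for \(x\in Z'\) and
\(\|p_y\|\leq C\Lambda^{\beta(y)}\).  Then
\[
 \epsilon_x^{-1}\langle p_y,\tilde\kappa_x\rangle\epsilon_y
 =\delta_{xy}+O(\epsilon_y\|p_y\|)=\delta_{xy}+O(N^{-3}).
\]
As \(|Z'|\leq N\), the determinant of
\((\langle p_y,\tilde\kappa_x\rangle)_{x,y\in Z'}\) has modulus at least
\(1/2\).  Therefore
\[
 \Bigl\|\bigwedge_{x\in Z'}\tilde\kappa_x\Bigr\|
 \geq\frac12\prod_{x\in Z'}\|p_x\|^{-1},
 \qquad
 \Bigl\|\bigwedge_{x\in Z'}T\tilde\kappa_x\Bigr\|
 \leq\prod_{x\in Z'}\epsilon_x.
\]
All singular values of \(T|_E\) are at most one, so \(T\) multiplies volumes
on any subspace of \(E\) by at least \(|\det T|_E|\).  Hence
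\[
 \prod_{a\in\cA}|\phi(a)|\leq2\prod_{x\in Z'}\epsilon_x\|p_x\|
 \leq\prod_{x\in Z'}\Lambda^{\beta(x)+3\lg N-w_{\cA}(x)}.\qedhere
\]
\end{proof}

We use the one-point case of the Ohsawa--Takegoshi extension theorem
\cite{OT}; see the proof of \cite[Proposition~3.1]{Dem92b}.  If \(\varphi\)
is plurisubharmonic on a ball \(B\subset\C^m\), \(a\in B\), and
\(\varphi(a)>-\infty\), then there is a holomorphic function \(h\) on \(B\)
with
\begin{equation}\label{eq:OT}
 h(a)=e^{\varphi(a)},\qquad\int_B|h|^2e^{-2\varphi}\leq C_B.
\end{equation}
The constant depends only on \(m\) and on the radius of \(B\).

\begin{lemma}[Decay of the cost of a shell]\label{lem:decay}
Let \(Q'\) be a child of \(Q\), and put \(\cA=Q\setminus Q'\).  For every
\(t\geq0\),
\[
 \sum_{R\in\mathcal G_t(Q')}
 \Bigl(\max_{x\in R}w_{\cA}(x)-3^{t+1}L(R)\Bigr)_+\leq C\nu^tN.
\]
\end{lemma}

\begin{proof}
Let \(Z\) consist of one maximizing point from each \(R\), and take
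\(c\in Q'\) and \(\varphi\) from Lemma~\ref{lem:weight}.  For \(a\in\cA\) we
have \(u(a,c)<L(Q')\), so \(\varphi(a)\geq-\nu^tu(a,c)\) by \eqref{eq:uv}.
On \(3\B\) we have \(\varphi\leq\nu^t\), by the maximum principle.

Apply \eqref{eq:OT} on \(3\B\) to the weight \((m\log\Lambda)\varphi\) at
the point \(a\).  The resulting function vanishes on \(Z\), because
\(|z-x|^{-2m}\) is not integrable near \(x\).  It is bounded by
\(C\Lambda^{m\nu^t}\) on \(2\B\).  After normalization, we get \(h_a\) with
\[
 h_a|_Z=0,\qquad\sup_{2\B}|h_a|\leq1,\qquad
 -\lg|h_a(a)|\leq2m\nu^tu(a,c).
\]
Put \(\phi=|\cA|^{-1}\sum_a\zeta_ah_a\), where the \(\zeta_a\) are
independent and uniform on the unit circle.  Jensen's formula in the
variable \(\zeta_a\) gives \(\E\lg|\phi(a)|\geq\lg|h_a(a)|-\lg N\).  By
\eqref{eq:shell}, some choice of the \(\zeta_a\) therefore satisfies
\(-\sum_a\lg|\phi(a)|\leq C\nu^tN\).

If \(x\in Z\cap R\), then \(u(x,y)<L(R)\) for all other \(y\in Z\).  Hence
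\(\beta(x)+3\lg N\leq3^{t+1}L(R)\), and Lemma~\ref{lem:recip} completes the
proof.
\end{proof}

\begin{proposition}\label{prop:cheap}
There is \(x\in Q_0\) with \(w_{Q_0\setminus\{x\}}(x)\leq CN\).
\end{proposition}

\begin{proof}
Let \(Q_0\supset Q_1\supset\dots\supset Q_T\) be the random branch that
moves to a uniformly chosen child until it reaches a leaf.  Put
\(\cA_s=Q_{s-1}\setminus Q_s\) and
\[
 Y_{s,t}=\Bigl(\max_{x\in Q_{s+t}}w_{\cA_s}(x)-3^{t+1}L(Q_{s+t})\Bigr)_+
 \qquad(s\geq1,\ t\geq0),
\]
with \(Y_{s,t}=0\) if \(s+t>T\).  Lemma~\ref{lem:decay} says that
\(\E[Y_{s,t}\mid Q_s]\leq CN(11/12)^t\).

Put \(\gamma=1.01\), so that \(11\gamma^2/12<1\).  For a node \(Q_j\) of
generation \(j\), define
\[
 \Psi(Q_j)=\sum_{s=1}^j\sum_{t\geq0}\gamma^{s+2t-j}\,\E[Y_{s,t}\mid Q_j].
\]
Then \(\Psi(Q_0)=0\).  If \(Q_j\) is not a leaf, the average of \(\Psi\)
over its children is at most \(\gamma^{-1}\Psi(Q_j)+CN\).  By always moving
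to a child that minimizes \(\Psi\), we find a branch ending in a leaf
\(Q_T\) with \(\Psi(Q_T)\leq CN\).

Fix this branch and a point \(x\in Q_T\), and put
\(t_s=\lfloor(T-s)/2\rfloor\).  Since \(s+2t_s\geq T-1\), we have
\(\sum_sY_{s,t_s}\leq\gamma\Psi(Q_T)\).  By \eqref{eq:growth},
\(L(Q_{s+t_s})\leq150N\cdot200^{-t_s}\).  Each value of \(t_s\) occurs at
most twice, so
\[
 \sum_{s=1}^Tw_{\cA_s}(x)
 \leq\sum_{s=1}^T\Bigl(Y_{s,t_s}+450N(3/200)^{t_s}\Bigr)\leq CN.
\]
Finally, \(w_{Q_T\setminus\{x\}}(x)\leq CN\) by \eqref{eq:shell} and
\eqref{eq:naive}.  Subadditivity of the cost gives the result.
\end{proof}

Let \(\cH\) be the Cameron--Martin space of \(W\).  By \eqref{eq:density},
up to a constant factor,
\[
 \|h\|_{\cH}^2=\int_{\R^m}|\hat h(\xi)|^2e^{\log^2(2+|\xi|)}\dd\xi.
\]
Write \(j^1h(y)=(h(y),Dh(y))\in\R^m\times\R^{m\times m}\).

\begin{theorem}[Interpolation on a simple cycle]\label{thm:interp}
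Every \(N\)-simple cycle has a point \(x\) with the following property.  For
each unit vector \(J\in\R^m\times\R^{m\times m}\), there is
\(h\in C_c^\infty(\R^m,\R^m)\) such that \(j^1h(x)=J\), \(j^1h\) vanishes at
all other points of the cycle, and
\[
 \|h\|_{C^2}+\|h\|_{\cH}\leq\Lambda^{CN}.
\]
\end{theorem}

\begin{proof}
Take \(x\) from Proposition~\ref{prop:cheap}.  There is a holomorphic
function \(H\) on \(\B\) that vanishes on \(Q_0\setminus\{x\}\), with
\(H(x)=1\) and \(|H|\leq\Lambda^{CN}\).  Fix a cutoff \(\chi\), supported in
the open unit ball of \(\R^m\) and equal to one near the origin, with
\(|\partial^\alpha\chi|\leq C^{|\alpha|+1}|\alpha|!^2\).  Put
\(\rho=\Lambda^{-5\sqrt N}\) and
\[
 h_0(y)=\chi\bigl((y-x)/\rho\bigr)\operatorname{Re}H(y)^2.
\]
Every point of the cycle within distance \(\rho\) of \(x\) belongs to
\(Q_0\).  So the \(1\)-jet of \(h_0\) vanishes at all points of the cycle
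except \(x\), where \(h_0=1\).  Multiplying \(h_0\) by an affine map with
coefficients at most \(\Lambda^{CN}\), we obtain \(h\) with the required
jets.

Cauchy's estimates give
\(|\partial^\alpha h|\leq\Lambda^{CN}(C/\rho)^{|\alpha|}|\alpha|!^2\).  This
bounds the \(C^2\) norm, and integration by parts gives
\[
 |\hat h(\xi)|\leq\Lambda^{CN}\exp\bigl(-c\sqrt{\rho|\xi|}\bigr).
\]
On \(|\xi|\leq\rho^{-2}\), both the weight \(e^{\log^2(2+|\xi|)}\) and the
volume are at most \(\Lambda^{CN}\).  On \(|\xi|>\rho^{-2}\), we have
\(\sqrt{\rho|\xi|}\geq|\xi|^{1/4}\), and the exponential decay dominates the
weight.  This bounds \(\|h\|_{\cH}\).
\end{proof}

\section{A first-moment bound for marked orbits}\label{sec:moment}

Extend \(F\) and \(\pi\) to compactly supported maps on \(\R^m\), of class
\(C^2\) and \(C^\infty\) respectively.  Let \(\Omega\) be a closed ball
containing \(M\) and \(\pi(\R^m)\).  Put \(G=F+W\) and
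\(f=\pi\circ G\colon\Omega\to\Omega\).  From now on, \(Df^k\) denotes the
derivative in \(\R^m\).  At a fixed point of \(f^k\) in \(M\), its spectrum
is that of the tangent map together with \(m-d\) zeros.

Call a realization \emph{\(\Lambda\)-regular} if \(G|_M\in\cD^2\), the first
and second derivatives of \(G\) and \(f\) on \(\Omega\) have norm at most
\(\Lambda/2\), and \(|f(x)-f(y)|\geq2|x-y|/\Lambda\) on \(M\).  Every
realization with \(G|_M\in\cD^2\) is \(\Lambda\)-regular for some integer
\(\Lambda\geq4\).  It therefore suffices to work with a fixed \(\Lambda\).

For a periodic orbit \((x_i)\) of \(f\) in \(M\), put
\[
 \Delta(p)=\max_i|x_{i+p}-x_i|,\qquad\delta(p)=-\lg\Delta(p).
\]
The function \(\Delta\) is subadditive, and it vanishes exactly on the
multiples of the minimal period.

\begin{proposition}\label{prop:moment}
There is a constant \(K\) such that, for almost every \(\Lambda\)-regular
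realization, the following holds for all \(N\) beyond some \(N_0\).  Let
\((x_i)\) be an orbit of minimal period \(n\), and let \(1\leq k\leq n\).
Suppose that
\begin{equation}\label{eq:hypoth}
 N\geq\max\{k,\lg n\},\qquad
 \delta(p)\leq\max\{\sqrt N,Np/k\}\quad(0<p<k),
\end{equation}
and that \(\delta(k)\geq(K+1)N\).  Then, for some \(i\), every eigenvalue
\(\lambda\) of \(Df^k(x_i)\) satisfies
\(\bigl||\lambda|-1\bigr|>\Lambda^{-KN}\).
\end{proposition}

\begin{proof}
Put \(\eps=\Lambda^{-KN}\).  All constants in this proof are independent of
\(K\), which is chosen last.

\smallskip
\noindent\emph{Step 1: the first moment.}
Let \(\eta_0,\eta_1,\dots\) be independent standard Gaussian vectors in
\(\R^m\times\R^{m\times m}\), independent of \(W\).  For \(y\in M\), define
a noisy orbit by \(y_0=y\) and
\begin{equation}\label{eq:noisy}
 (z_i,B_i)=j^1G(y_i)+\eps\eta_i,\qquad y_{i+1}=\pi(z_i).
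\end{equation}
Put \(B=D\pi(z_{k-1})B_{k-1}\cdots D\pi(z_0)B_0\).  By
Appendix~\ref{app:regression}, the law of \((z_{k-1},B_{k-1})\) given the
earlier pairs is Gaussian.  For a constant \(C_1\) fixed in Step~2, let
\(E_k(y)\) be the event that
\begin{enumerate}[label=\textup{(\roman*)}]
 \item the covariance of this conditional law is at least
 \(\Lambda^{-C_1N}I\);
 \item \(z_{k-1}\in U\) and \(|\pi(z_{k-1})-y|\leq\Lambda^{C_1N}\eps\);
 \item \(\|B_{k-1}\|\leq\Lambda\), and \(B\) has an eigenvalue \(\lambda\)
 with \(\bigl||\lambda|-1\bigr|\leq\Lambda^{C_1N}\eps^{1/m}\).
\end{enumerate}

Condition on the earlier pairs, which determine whether (i) holds.  If it
does, the conditional density is at most \(\Lambda^{CN}\).  The set of
\(z_{k-1}\) satisfying (ii) has volume at most \(\Lambda^{CN}\eps^d\).  Now
fix \(z_{k-1}\).  Multiplying \(B_{k-1}\) by a positive scalar multiplies
all eigenvalues of \(B\) by that scalar.  By polar coordinates, the set of
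\(B_{k-1}\) satisfying (iii) has volume at most \(\Lambda^{CN}\eps^{1/m}\).
Hence
\[
 \Pp(E_k(y))\leq\Lambda^{C_2N}\eps^{d+1/m},
\]
where \(C_2\) depends on \(C_1\).  Put
\[
 V_N=\eps^{-d}\sum_{k\leq N}\int_M\Pp(E_k(y)\mid W)\dd y.
\]
If \(K\geq m(C_2+1)\), then \(\E V_N\leq CN\Lambda^{-N}\).  Thus \(V_N\to0\)
almost surely.

\smallskip
\noindent\emph{Step 2: an exceptional orbit makes \(V_N\) large.}
Suppose that an orbit satisfies the hypotheses but not the conclusion.  Let
\(\tilde x_i\) be the \(k\)-periodic extension of \(x_0,\dots,x_{k-1}\).
For all \(i\),
\[
 |x_i-\tilde x_i|\leq n\Delta(k)\leq\eps,
 \qquad|f(\tilde x_i)-\tilde x_{i+1}|\leq\eps.
\]
For \(0<p<k\), we have \(\Delta(p)\geq\Lambda^{-N}\).  During the \(k\)
steps after a time at which \(\Delta(p)\) is attained, the distance
\(|x_{i+p}-x_i|\) stays above \(\Lambda^{-2N}\).  So the points
\(\tilde x_0,\dots,\tilde x_{k-1}\) are at mutual distance at least
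\(\frac12\Lambda^{-2N}\), and
\(\max_i|\tilde x_{i+p}-\tilde x_i|\geq\Delta(p)/2\).  For \(K\geq5\), it
follows that \((\tilde x_i)\), with \(A_i=Df(\tilde x_i)\), is an
\(N\)-simple cycle.  Shift the indices of both sequences so that the point
given by Theorem~\ref{thm:interp} is \(\tilde x_{k-1}\).

Let \(y\in M\) with \(|y-x_0|\leq\eps\), and suppose that \(|\eta_i|\leq N\)
for all \(i<k\).  The latter event has probability at least \(1/2\).  For
large \(K\), induction on \(i\) and \(\Lambda\)-regularity give
\[
 |y_i-x_i|+|y_i-\tilde x_i|\leq\Lambda^{CN}\eps\quad(0\leq i\leq k),
 \qquad\|B-Df^k(x_0)\|\leq\Lambda^{CN}\eps.
\]
Also \(\|B_{k-1}\|\leq\Lambda\), and \(z_{k-1}\in U\) for large \(N\),
because \(G(M)\) is a compact subset of \(U\).  Since
\(|x_k-x_0|\leq\eps\), this gives (ii).

By assumption, \(Df^k(x_0)\) has an eigenvalue \(\lambda_0\) with
\(\bigl||\lambda_0|-1\bigr|\leq\eps\).  Then
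\(|\det(B-\lambda_0)|\leq\Lambda^{CN}\eps\), so \(B\) has an eigenvalue
within \(\Lambda^{CN}\eps^{1/m}\) of \(\lambda_0\).  This gives (iii).

For (i), fix a unit vector \(J\) and take \(h\) from
Theorem~\ref{thm:interp}.  Its \(C^2\) bound gives, for large \(K\),
\[
 |j^1h(y_i)|\leq\Lambda^{CN}\eps\quad(0\leq i<k-1),
 \qquad\langle J,j^1h(y_{k-1})\rangle\geq\tfrac12.
\]
By \eqref{eq:regression}, the conditional variance in the direction \(J\) is
at least \(\Lambda^{-CN}\).

Thus \(E_k(y)\) holds if \(C_1\) is large enough, and this choice does not
depend on \(K\).  The set of such \(y\) has volume at least \(c\eps^d\), so
\(V_N\geq c/2\).  By Step~1, this is impossible for large \(N\).
\end{proof}

\section{Multiple covers and the proof of the main theorem}\label{sec:covers}

Fix a \(\Lambda\)-regular realization for which
Proposition~\ref{prop:moment} holds.  It remains to verify
\eqref{eq:hypoth} for \(k=n\) with \(N=O(n)\).  As in \cite{CMY}, an orbit
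that nearly closes up early produces a multiplier near a root of unity.  At
most \(m\) such multipliers can coexist.

\begin{lemma}[Resonances]\label{lem:resonance}
Let \((x_i)\) be an orbit of minimal period \(n\).  Fix \(i\in\Z\) and
\(k\geq1\), and put \(\hat x(\zeta)=\sum_{q=0}^{n-1}\zeta^{-q}x_{i+qk}\) for
\(\zeta^n=1\).  If \(p\) is a multiple of \(k\) with \(\Delta(p)>0\), there
is an \(n\)-th root of unity \(\zeta\) such that
\begin{gather}
 \bigl|\lg|\hat x(\zeta)|+\delta(p)\bigr|\leq k+2\lg n,\label{eq:size}\\
 \dist\bigl(\zeta,\spec Df^k(x_i)\bigr)^m\leq\Lambda^{Ck}n^2\Delta(k).
 \label{eq:near}
\end{gather}
\end{lemma}

\begin{proof}
The sequence \(e_q=x_{i+qk+p}-x_{i+qk}\) is \(n\)-periodic.  Since \(f\) is
\((\Lambda/2)\)-Lipschitz, \(e_*=\max_q|e_q|\) lies between
\(2\Lambda^{-k}\Delta(p)\) and \(\Delta(p)\).  Choose \(\zeta\) maximizing
the modulus of
\[
 \hat e(\zeta)=\sum_{q=0}^{n-1}\zeta^{-q}e_q=(\zeta^{p/k}-1)\hat x(\zeta).
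\]
Then \(e_*\leq|\hat e(\zeta)|\leq ne_*\).  In particular,
\(1/n\leq|\zeta^{p/k}-1|\leq2\), and \eqref{eq:size} follows.

Put \(A=Df^k(x_i)\).  All the points \(x_{i+qk}\) lie within \(n\Delta(k)\)
of \(x_i\), and \(\|D^2f^k\|\leq\Lambda^{3k}\) on \(\Omega\).  Hence
\(|e_{q+1}-Ae_q|\leq\Lambda^{3k}n\Delta(k)e_*\).  Summing against
\(\zeta^{-q}\) gives
\[
 |(\zeta-A)\hat e(\zeta)|\leq\Lambda^{3k}n^2\Delta(k)|\hat e(\zeta)|.
\]
Since \(\|A\|\leq\Lambda^k\), we get
\(|\det(\zeta-A)|\leq\Lambda^{Ck}n^2\Delta(k)\), which implies
\eqref{eq:near}.
\end{proof}

\begin{corollary}\label{cor:closing}
There is a constant \(K'\) such that, if \(N\geq N_0\), \(1\leq k\leq n\),
\eqref{eq:hypoth} holds, and \(\delta(k)\geq K'N\), then \(k=n\).
\end{corollary}

\begin{proof}
If \(k<n\), then \(\Delta(k)>0\).  Apply Lemma~\ref{lem:resonance} with
\(p=k\).  For large \(K'\geq K+1\), it shows that every matrix \(Df^k(x_i)\)
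has an eigenvalue within \(\Lambda^{-KN}\) of the unit circle.  This
contradicts Proposition~\ref{prop:moment}.
\end{proof}

\begin{proposition}[Long orbits are simple]\label{prop:simple}
There is an integer \(S\geq1\) such that, for all large \(n\), every orbit
of minimal period \(n\) satisfies
\[
 \delta(p)\leq\max\{\sqrt n,Sp\}\qquad(0<p<n).
\]
\end{proposition}

\begin{proof}
We first describe a descent step.  Suppose that \(0<p<n\) and
\(\delta(p)\geq4K'\max\{p,N_0,\lg n\}\).  Let \(k\leq p\) be the least
positive integer with \(\delta(k)>\delta(p)/2\), and put
\[
 N=\Bigl\lfloor\frac{\delta(p)}{2K'}\Bigr\rfloor
 \geq\frac{\delta(p)}{4K'}.
\]
Then \(\delta(k)\geq K'N\) and \(N\geq\max\{k,N_0,\lg n\}\).  Since \(k<n\),
Corollary~\ref{cor:closing} shows that the second part of \eqref{eq:hypoth}
fails for some \(0<p'<k\).  Using also the minimality of \(k\), we obtain
\begin{equation}\label{eq:descent}
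 \delta(p')\leq\frac{\delta(p)}2,\qquad
 \delta(p')\geq\sqrt{\frac{\delta(p)}{4K'}},\qquad
 \frac{\delta(p')}{p'}\geq\frac1{4K'}\,\frac{\delta(p)}p.
\end{equation}

Let \(S_0\geq4K'\) be a large constant, and take \(S\geq S_0(4K')^m\).
Suppose that \(n\) is large and that \(p_0\) violates the conclusion.  Then
we may apply \eqref{eq:descent} \(m\) times.  This produces
\(p_0,\dots,p_m\in(0,n)\) with
\[
 \delta(p_{s+1})\leq\delta(p_s)/2,\qquad
 \delta_*:=\delta(p_m)\geq\max\bigl\{S_0p_m,\ cn^{2^{-m-1}}\bigr\}.
\]
Put \(k=\gcd(n,p_0,\dots,p_m)\leq p_m\).  Modulo \(n\), the integer \(k\) is
a combination of the \(p_s\) with coefficients in \([0,n)\).  Hence
\(\Delta(k)\leq(m+1)n\Lambda^{-\delta_*}\).

Apply Lemma~\ref{lem:resonance} with \(i=0\) to each \(p_s\), and call the
resulting roots of unity \(\zeta_0,\dots,\zeta_m\).  The numbers
\(\delta(p_s)\) differ pairwise by at least \(\delta_*>2(k+2\lg n)\), so the
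\(\zeta_s\) are distinct by \eqref{eq:size}.  They are therefore at mutual
distance at least \(4/n\).  On the other hand, \eqref{eq:near} gives
\[
 \dist\bigl(\zeta_s,\spec Df^k(x_0)\bigr)^m
 \leq(m+1)n^3\Lambda^{Ck-\delta_*}<n^{-m},
\]
provided \(S_0\geq2C\) and \(n\) is large.  So the \(m\times m\) matrix
\(Df^k(x_0)\) has \(m+1\) distinct eigenvalues, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider an orbit of large minimal period \(n\).  By
Proposition~\ref{prop:simple}, it satisfies \eqref{eq:hypoth} with \(k=n\)
and \(N=Sn\), and \(\delta(n)=\infty\).  Proposition~\ref{prop:moment} shows
that its multipliers are at distance more than \(\Lambda^{-KSn}\) from the
unit circle.

Any other periodic orbit satisfies \eqref{eq:hypoth} with \(k=n\) once \(N\)
is large enough, so it is hyperbolic as well.  By compactness, there are
only finitely many orbits of each period.  Thus \eqref{eq:hyp} holds at the
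minimal period of every periodic point, for some random \(C\).  It passes to
multiples of that period, because
\(\bigl||\lambda|^q-1\bigr|\geq\bigl||\lambda|-1\bigr|\).

Finally, let \(x\neq y\) be fixed points of \(f^n\), and put
\(A=Df^n(x)\).  By \eqref{eq:hyp}, \(|\det(A-I)|\geq e^{-Cmn}\).  Since
\(\|A\|\leq\Lambda^n\), it follows that \(\|(A-I)^{-1}\|\leq e^{C'n}\).
Taylor's formula gives \(|(A-I)(y-x)|\leq\Lambda^{3n}|y-x|^2\).  Hence
\(|y-x|\geq e^{-C''n}\), and \eqref{eq:count} follows by comparing volumes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:prevalent}]
For positive integers \(C\) and \(n\), consider the set of \(G\in\cD^r\) for
which some fixed point of \((\pi\circ G)^n\) has a multiplier \(\lambda\)
with \(\bigl||\lambda|-1\bigr|\leq e^{-Cn}\).  This set is relatively
closed.  So the set where \eqref{eq:hyp} fails for every \(C\) is Borel, and
we have just seen that \eqref{eq:hyp} implies \eqref{eq:count}.  By
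Theorem~\ref{thm:main}, every translate of this set is null for the law of
\(W|_M\).  That law is tight on the Polish space \(C^r(M,\R^m)\).  Its
normalized restriction to a compact set of positive measure is the required
probe.
\end{proof}

\section{Discussion and scope}\label{sec:discussion}

Corollary~\ref{cor:prevalent} answers Arnold's problem affirmatively for
\(C^\infty\) diffeomorphisms in the sense of prevalence.  In particular, the
Artin--Mazur zeta function \(\exp\sum_nP_n(f)z^n/n\) of a prevalent smooth
diffeomorphism has a positive radius of convergence.  There is no conflict
with the fast growth found in \cite{K00,Berger}.  Those results concern
Baire-generic maps or families, and a residual set can be shy.

The probe depends neither on the base map nor on its smoothness, and the
proof uses only two derivatives of \(F\).  We have not treated \(1<r<2\).
Our probe is also not analytic, unlike that of \cite{KH07}.  Its spectral
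density enters at one place, where Theorem~\ref{thm:interp} needs a cutoff
at scale \(\Lambda^{-5\sqrt N}\) with cost \(\Lambda^{O(N)}\).

Invertibility is used through the lower bound in \eqref{eq:C1}, which
prevents two points from approaching each other suddenly.
Proposition~\ref{prop:flat} depends on this, and we make no claim about
noninvertible \(C^\infty\) maps.  We also do not address volume-preserving
or symplectic maps, since the rescaling in Step~1 of
Proposition~\ref{prop:moment} leaves those classes.

\appendix

\section{Gaussian regression along a noisy orbit}\label{app:regression}

We verify the statement about \eqref{eq:noisy} used in
Proposition~\ref{prop:moment}.  Write \(o_i=(z_i,B_i)\).  Given \(W\), the
density of \((o_0,\dots,o_{k-2})\) is proportional to
\[
 \exp\Bigl(-\frac1{2\eps^2}\sum_{i<k-1}
 \bigl|o_i-j^1F(y_i)-j^1W(y_i)\bigr|^2\Bigr).
\]
The points \(y_0,\dots,y_{k-1}\) are functions of \(y\) and of these
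observations alone.  By Bayes' formula, the conditional law of \(W\) is
therefore the same as if the points had been fixed in advance.  It is
Gaussian.  Hence so is the conditional law of \(o_{k-1}\).

Define \(L_ih=j^1h(y_i)\) for \(h\in\cH\), and put
\(\Sigma=I+\eps^{-2}\sum_{i<k-1}L_i^*L_i\).  Completing the square shows
that the conditional variance of \(\langle J,j^1W(y_{k-1})\rangle\) is
\(\langle g,\Sigma^{-1}g\rangle_{\cH}\), where \(g=L_{k-1}^*J\).  The last
noise term can only increase the variance.  By the Cauchy--Schwarz
inequality, every nonzero \(h\in\cH\) therefore satisfies
\begin{equation}\label{eq:regression}
 \operatorname{Var}\bigl(\langle J,o_{k-1}\rangle\mid o_0,\dots,o_{k-2}\bigr)
 \geq\frac{\langle J,j^1h(y_{k-1})\rangle^2}
 {\|h\|_{\cH}^2+\eps^{-2}\sum_{i<k-1}|j^1h(y_i)|^2}.
\end{equation}

\end{document}
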